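\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\res}{\operatorname{res}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prob}[defn]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE Entire curves of minimal growth on K3 surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
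\end{center}

\begin{abstract}
We call an entire curve $f\colon\C\to X$ cylindrical if the norm of $f'(z)$ is comparable to $1/(1+|z|)$. Such a curve is a Brody curve of order zero, and its characteristic function is comparable to $(\log r)^2$. On a compact surface it is always Zariski dense. We prove that every K3 surface, projective or not, contains a cylindrical curve, and that on almost every K3 surface no non-constant entire curve grows more slowly. In particular, a compact K\"ahler manifold with a non-constant entire curve of order less than two need not contain a rational curve. This solves the K\"ahler case of a problem of Noguchi and Winkelmann.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{An introduction to entire curves of slow growth}

\subsection{Growth of entire curves and rational curves}

Let $(X,\omega)$ be a compact K\"ahler manifold. An {\em entire curve} is a holomorphic map $f\colon\C\to X$. Its {\em characteristic function} $T_f$ and its {\em order} $\rho_f$ are defined by
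$$
A_f(r)=\int_{|z|<r}f^*\omega,\qquad T_f(r)=\int_1^r A_f(t)\frac{dt}{t},\qquad
\rho_f=\limsup_{r\to\infty}\frac{\log T_f(r)}{\log r}.
$$
It is a {\em Brody curve} if $\|f'\|$ is bounded, and it is {\em Zariski dense} if its image lies in no proper closed analytic subset of $X$. We write $u\asymp v$ when $u/v$ stays between two positive constants.

A rational curve has $T_f(r)\asymp\log r$, whereas a non-constant entire curve in a complex torus has order at least two. Several results connect growth of order less than two with rational curves. Noguchi and Winkelmann \cite{NW} proved that a compact K\"ahler surface receiving a non-degenerate meromorphic map from $\C^2$ of order less than two is rational. Campana and Winkelmann extended this to all dimensions, and also proved a statement in the opposite direction.

\begin{thm}[Campana--Winkelmann, \cite{CW1,CW2}]\label{thm_CW}
A compact K\"ahler manifold of dimension $n$ that receives a non-degenerate meromorphic map from $\C^n$ of order less than two is rationally connected. Every rationally connected projective manifold contains a dense entire curve of order zero.
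\end{thm}

For a single entire curve the following problem was posed in \cite[Problem 4.2]{NW}.

\begin{prob}[Noguchi--Winkelmann]\label{prob_NW}
Let $X$ be a projective, or compact K\"ahler, manifold with a non-constant entire curve of order less than two. Does $X$ contain a rational curve?
\end{prob}

Bounds on the derivative are a separate matter. By Brody's lemma a compact manifold with a non-constant entire curve has a non-constant Brody curve, but Zariski density can be lost in the process. Winkelmann \cite{W} found a projective threefold which has dense entire curves, although all its non-constant Brody curves lie in one divisor.

\subsection{Cylindrical curves}

The curves constructed in this paper satisfy a two-sided estimate that controls the growth, the derivative and the Zariski closure at the same time.

\begin{defn}
An entire curve $f$ is {\em cylindrical} if $\|f'(z)\|\asymp(1+|z|)^{-1}$ on $\C$.
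\end{defn}

Thus $f$ is an immersion, and the induced metric is complete and is comparable near infinity to that of a half-infinite round cylinder.

\begin{prop}\label{prop_cyl}
A cylindrical curve $f\colon\C\to X$ is a Brody curve with $T_f(r)\asymp(\log r)^2$ for large $r$. Its image is not contained in a compact complex curve. In particular, $f$ is Zariski dense if $X$ is a surface.
\end{prop}

\begin{proof}
The first assertion follows by integration. Suppose that $f=\nu\circ g$, where $\nu\colon Y\to X$ is the normalization of an irreducible compact curve. Let $Y^\circ\subset Y$ be the set where $d\nu\ne0$, with the metric induced from $X$. Then $g\colon\C\to Y^\circ$ is a local isometry with complete source. Hence it is a covering, and $Y^\circ$ is complete. The points of $Y\setminus Y^\circ$ are at finite distance, so there are none. It follows that $Y$ is an elliptic curve and $g$ is its universal covering. Then $\|f'\|$ is bounded away from zero, which is a contradiction.
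\end{proof}

\subsection{Cylindrical curves on elliptic surfaces}

On an elliptic K3 surface with a section one can write down a cylindrical curve almost explicitly: it is a section with one logarithmic singularity. This example will also settle one case of the main theorem.

\begin{prop}\label{prop_elliptic}
Let $\pi\colon X\to\PP^1$ be an elliptic K3 surface with a section. Then for some $b\in\PP^1$ there is a holomorphic section of $\pi$ over $\PP^1\setminus\{b\}\simeq\C$ which is a cylindrical curve.
\end{prop}

\begin{proof}
{\em Step 1.} Let $\JJ$ be the sheaf of holomorphic sections of $\pi$ passing through the identity components of the fibres. We use Kodaira's exact sequence
$$
0\to R^1\pi_*\Z\to R^1\pi_*\mathcal O_X\xrightarrow{\ \exp\ }\JJ\to0,
$$
where $\exp$ is the fibrewise exponential map and $R^1\pi_*\mathcal O_X\simeq\Omega^1_{\PP^1}$, see \cite[V.9 and V.12]{BHPV}. It gives an exact sequence
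$$
H^1(R^1\pi_*\Z)\to H^1(\Omega^1_{\PP^1})=\C\xrightarrow{\ e\ }H^1(\JJ)\to H^2(R^1\pi_*\Z).
$$

The last group is finite. Indeed, $H^0(R^2\pi_*\Q)$ is dual to the space generated by the components of the fibres, modulo the relations which make all fibres equal. By Zariski's lemma this space embeds in $H_2(X,\Q)$. So $H^2(X,\Q)\to H^0(R^2\pi_*\Q)$ is onto, and the Leray spectral sequence embeds $H^2(R^1\pi_*\Q)$ in $H^3(X,\Q)=0$.

The kernel of $e$ spans $\C$ over $\R$. Indeed, the classes in the transcendental lattice vanish on all fibres, so they define elements of $H^1(R^1\pi_*\Z)$. Their images span $H^1(R^1\pi_*\mathcal O_X)=H^2(X,\mathcal O_X)$ over $\R$. Consequently the numbers $h$ for which $e(h)$ is torsion are dense in $\C$.

{\em Step 2.} Choose an affine coordinate $z$ such that the fibres over $V=\{|z|<2\}$ are smooth, and put $U=\PP^1\setminus\{|z|\le1\}$. A non-zero section of $R^1\pi_*\Z$ over $V$ gives a nowhere vanishing holomorphic form $\lambda$ on $V$. For $|b|<1$ the expression
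$$
s_b=\exp\Big(\frac{\log(z-b)}{2\pi i}\,\lambda\Big)
$$
is a single-valued section of $\JJ$ over $V\setminus\{b\}$. Its restriction to $U\cap V$ defines a \v Cech class $c(b)\in H^1(\JJ)$. Identifying $H^1(\Omega^1_{\PP^1})$ with $\C$ by integration over a circle, we have $c(b)-c(0)=e(h(b))$, where
$$
h(b)=\frac1{2\pi i}\oint_{|z|=3/2}\log(1-b/z)\,\lambda=-\int_0^b\lambda .
$$
By Step 1, $nc(0)=e(h_0)$ for some $n\ge1$ and $h_0\in\C$. The function $h_0+nh$ is open, so we can choose $b$ and $N\ge1$ with $Nc(b)=0$. Then $Ns_b=s_U-s_V$ on $U\cap V$ for some $s_U\in\JJ(U)$ and $s_V\in\JJ(V)$. The sections $s_U$ and $Ns_b+s_V$ glue to a section $f$ over $\PP^1\setminus\{b\}$.

{\em Step 3.} Being a section, $f$ is an immersion. Near $b$, write $f$ locally as the exponential of $N\lambda\log(z-b)/2\pi i$ plus a form holomorphic at $b$. At a given point $z$ we bring this expression into a bounded fundamental domain by subtracting an integral combination of two basic periods, with coefficients $O(|\log|z-b||)$. Differentiating, we obtain $N\lambda/2\pi i(z-b)+O(|\log|z-b||)$. Hence $\|df/dz\|\asymp|z-b|^{-1}$ near $b$. This is the required estimate in the coordinate $1/(z-b)$.
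\end{proof}

\subsection{Entire curves on K3 surfaces}

Buzzard and Lu \cite{BL} proved that projective elliptic and Kummer K3 surfaces are dominated by $\C^2$. Cantat \cite{Ca} observed that K3 surfaces without compact curves contain entire curves, and Kamenova, Lu and Verbitsky \cite{KLV} showed that the Kobayashi pseudometric vanishes on all K3 surfaces. Recently Xie and Zhao \cite{XZ} proved that Oka K3 surfaces are dense in the period domain, and the preprint \cite{OA} proves that all K3 surfaces are Oka. This gives dense entire curves on every K3 surface. The Oka property by itself, however, bounds neither their growth nor their derivative.

Zariski dense Brody curves are known on almost every K3 surface. They arise as leaves of the linear Levi-flat hypersurfaces of Koike and Uehara \cite{KU}, which exist on almost every K3 surface by a theorem of Lequen \cite{Le}. These curves are lines in real tori, and their order is two.

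\subsection{Chains of rational curves}

The curves of order zero in Theorem \ref{thm_CW} are obtained by attaching free rational curves one after another and smoothing the nodes. Infinite chains of unobstructed pseudo-holomorphic spheres were glued into cylinders by Gournay \cite{Go}. A K3 surface has no free rational curves, and every smooth rational curve on it has a one-dimensional obstruction space. For a finite union of rational curves there is a well known remedy: one deforms the surface so that only the sum of their classes remains algebraic, see \cite{BHT,CL}.

We will deform an infinite chain in a direction where no initial segment remains algebraic. The integral of the symplectic form over the first $k$ curves then determines the size of the $k$-th neck. If these integrals stay in a fixed small annulus, all necks open by comparable amounts, and the chain becomes a cylindrical curve.

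\section{Statement of the main results}

A {\em K3 surface} is a simply connected compact complex surface with a holomorphic symplectic form $\sigma$. It is always K\"ahler, and we do not assume that it is projective.

\begin{thm}\label{thm_main}
Every K3 surface contains a cylindrical curve. In particular, it contains a Zariski dense Brody curve $f$ of order zero, with $T_f(r)\asymp(\log r)^2$.
\end{thm}

We prove this in section \ref{sec_proof_main}. There are two main steps. The first is a smoothing theorem for infinite chains, Theorem \ref{thm_glue}, which applies to any normal crossing configuration of smooth rational curves on a K3 surface. The second is the construction, in section \ref{sec_model}, of a configuration for which that theorem applies to an open set of deformations. Verbitsky's description of orbit closures in the period domain then carries the result to all K3 surfaces of Picard number less than $20$. The remaining ones are covered by Proposition \ref{prop_elliptic}.

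The rate $(\log r)^2$ cannot be improved. Fix a norm on $H_2(X,\R)$. We call a K3 surface {\em Diophantine} if there are $c,\nu>0$ such that $|\int_\beta\sigma|\ge c\|\beta\|^{-\nu}$ for all non-zero $\beta\in H_2(X,\Z)$.

\begin{thm}\label{thm_sharp}
The periods of Diophantine K3 surfaces have full Lebesgue measure in the period domain. If $(X,\omega)$ is a Diophantine K3 surface, there is $c>0$ such that every non-constant entire curve $f\colon\C\to X$ satisfies
$$
\liminf_{r\to\infty}\frac{T_f(r)}{(\log r)^2}\ge c .
$$
\end{thm}

The proof is in section \ref{sec_proof_sharp}. Together, the two theorems determine the minimal growth of an entire curve on almost every K3 surface, up to a constant factor.

A K3 surface of Picard number zero contains no compact curves, so Theorem \ref{thm_main} has the following consequence.

\begin{cor}
There are compact K\"ahler surfaces that contain a Zariski dense entire curve of order zero and no rational curve. Thus Problem \ref{prob_NW} has a negative answer for K\"ahler manifolds.
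\end{cor}

The theorem also shows that the non-degenerate map in Theorem \ref{thm_CW} cannot be replaced by a Zariski dense entire curve: every smooth quartic surface is a counterexample. More precisely, we have the following classification, proved in section \ref{sec_proof_cor}.

\begin{cor}\label{cor_class}
For a compact K\"ahler surface $Y$ of Kodaira dimension at most zero, the following are equivalent:
\begin{enumerate}
\item $Y$ contains a Zariski dense entire curve of order zero;
\item $Y$ contains a Zariski dense entire curve of order less than two;
\item $Y$ is bimeromorphic to $\PP^2$, to a K3 surface or to an Enriques surface.
\end{enumerate}
\end{cor}

\begin{rem}
Projective K3 surfaces contain rational curves, so our results leave the projective case of Problem \ref{prob_NW} open. We also do not claim that our curves are dense in the classical topology.
\end{rem}

\section{Smoothing infinite chains of rational curves}

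In this section $X_s$ is a holomorphic family of K3 surfaces over a small ball $B\subset\C^n$ centred at $0$, and $\sigma_s$ is a holomorphic family of symplectic forms. We fix a normal crossing curve $C\subset X_0$ whose components are smooth and rational.

A {\em walk} in $C$ is an infinite sequence $R_0,p_0,R_1,p_1,\dots$ of components and nodes with $R_k\ne R_{k+1}$, $p_k\in R_k\cap R_{k+1}$ and $p_k\ne p_{k+1}$. Identifying the homology groups of the fibres, we define its {\em partial periods}
$$
\tau_k(s)=\sum_{j=0}^k\int_{[R_j]}\sigma_s .
$$

\begin{thm}\label{thm_glue}
For every $K\ge1$ there is $\varepsilon_0>0$ with the following property. Assume that $0<\varepsilon<\varepsilon_0$, that $|s|\le K\varepsilon$, and that some walk satisfies
$$
\varepsilon/K\le|\tau_k(s)|\le K\varepsilon\qquad\text{for all }k\ge0 .
$$
Then $X_s$ contains a cylindrical curve.
\end{thm}

We will describe separately the curves near a node and the curves near the rest of a component, and then match their boundaries.

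\subsection{Coordinates and boundary values}

Let $p$ be a node at which a walk passes from $R$ to $R'$. Choose coordinates $(x,y)$ on the fibres near $p$, holomorphic in $s$, such that $R=\{y=0\}$ and $R'=\{x=0\}$ for $s=0$. If $\sigma_s=g\,dx\wedge dy$, we replace $y$ by $\int_0^yg\,dy$ and get
$$
\sigma_s=dx\wedge dy .
$$
For the passage from $R'$ to $R$ we use the coordinates $(y,-x)$. Multiplying $\sigma_s$ by a constant only changes $K$. We may therefore assume that these charts contain the bidisc of radius $3$, that the bidiscs at different nodes are disjoint, and that they meet $C$ only in the axes.

Choose a smooth trivialization of the family in which the coordinates $x,y$ on the bidiscs of radius $2$ do not depend on $s$. We then view the $\sigma_s$ as forms on one smooth manifold. Note that a real $2$-plane in $TX_s$ is a complex line if and only if $\sigma_s$ vanishes on it. So an immersed $C^1$-surface is a complex curve in $X_s$ if and only if the pull-back of $\sigma_s$ is zero.

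Let $\HH=C^{1,1/2}(S^1,\C)$, with a Banach algebra norm. Denote by $\HH^+$ and $\HH^-$ the subspaces of functions whose Fourier coefficients are supported in degrees $\ge0$ and $\le-2$ respectively. Every $\varphi\in\HH$ decomposes as
$$
\varphi(x)=\varphi^+(x)+\frac{\res\varphi}{x}+\varphi^-(x),\qquad\varphi^\pm\in\HH^\pm,\quad\res\varphi\in\C,
$$
and the three projections are bounded by Privalov's theorem. Elements of $\HH^+$ extend to holomorphic functions on the unit disc $\Delta$ which are $C^1$ up to the boundary.

\subsection{Curves near a node}

For $t\in\C$ and $a,b\in\HH^+$ we call
$$
Z(t,a,b)=\{(x,y)\in\overline\Delta{}^2 : xy-xa(x)-yb(y)=t\}
$$
a {\em neck}. Suppose that $t,a,b$ are small. By Rouch\'e's theorem, for $1/2\le|x|\le1$ the equation has exactly one root $y\in\overline\Delta$, and this root is small. So this part of the neck is the graph of a function of $x$, holomorphic in the interior. We denote its restriction to $|x|=1$ by $\varphi$. In the same way the other boundary circle is a graph $x=\psi(y)$ over $|y|=1$.

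\begin{lem}\label{lem_neck}
There are a constant $C_0$ and holomorphic maps $\Phi,\Psi$ from a neighbourhood of the origin in $\C\times\HH^+\times\HH^+$ to $\HH^-$, vanishing at the origin together with their differentials, with the following properties. Let $\delta>0$ be small and let $|m|,\|\varphi^+\|,\|\psi^+\|\le\delta$.
\begin{enumerate}
\item There is a neck $Z$ with $|t|,\|a\|,\|b\|\le2\delta$ whose boundary values are
$$
\varphi=\varphi^++\frac mx+\Phi(m,\varphi^+,\psi^+),\qquad
\psi=\psi^++\frac my+\Psi(m,\varphi^+,\psi^+).
$$
\item If $|m|\ge C_0\delta^2$, then $Z$ is a smooth annulus, and the differential of its defining function has norm at least $\delta$ along $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
The Taylor coefficients $b_j$ of $b$ are bounded by $\|b\|$, so $(b,\varphi)\mapsto b\circ\varphi=\sum b_j\varphi^j$ is a holomorphic map to $\HH$ for $\|\varphi\|<1$. We apply the implicit function theorem to the equation
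$$
\varphi=a+t/x+\varphi\cdot(b\circ\varphi)/x
$$
and to the analogous equation for $\psi$. It shows that $\varphi$ and $\psi$ are holomorphic functions of $(t,a,b)$ with linear parts $a+t/x$ and $b+t/y$. If the neck is smooth, Stokes' formula gives
$$
0=\int_Zdx\wedge dy=2\pi i\,(\res\psi-\res\varphi).
$$
For fixed $a,b$ the neck is smooth for a dense set of $t$, so $\res\psi=\res\varphi$ in all cases. The differential of the map $(t,a,b)\mapsto(\res\varphi,\varphi^+,\psi^+)$ at the origin is the identity. Inverting this map proves (1), with $t=m+O(\delta^2)$.

For $0\le\theta\le1$ put $G_\theta=xy-\theta(xa+yb)$. At a point of $\overline\Delta{}^2$ where $\|dG_\theta\|\le\delta$ we have $x,y=O(\delta)$, and hence $G_\theta=O(\delta^2)$. If $C_0$ is large, no such point lies on $\{G_\theta=t\}$. These level sets are therefore smooth. They are graphs over $1/2\le|x|\le1$ and over $1/2\le|y|\le1$, and they meet the boundary of the bidisc of radius $1/2$ transversally, away from its corner. So they are all diffeomorphic to the one for $\theta=0$, which is an annulus.
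\end{proof}

\subsection{Curves near a component}

Suppose that a walk enters a component $R$ at a node $p$ and leaves it at a node $q$. Let $S\subset R$ be the complement of the disc $\{|y|<1\}$ at $p$ and the disc $\{|x|<1\}$ at $q$. For the first component of a walk there is no node $p$. In that case we remove only the second disc, omit all data at $p$, and put $m=0$ below.

Fix a Hermitian metric on $X_0$ which is Euclidean on the bidiscs of radius $2$. A small normal vector field $\xi$ along $S$, of class $C^{1,1/2}$, gives an embedding $\exp\xi$ of $S$. Over $1\le|y|\le3/2$ at $p$ and over $1\le|x|\le3/2$ at $q$ its image is a graph. We write its boundary circles as $x=\psi(y)$ at $p$ and $y=\varphi(x)$ at $q$, with $\psi,\varphi\in\HH$.

\begin{lem}\label{lem_piece}
For all small $(s,m,\psi^-,\varphi^-)\in B\times\C\times\HH^-\times\HH^-$ there is a unique small $\xi$ such that $\exp\xi(S)$ is a complex curve in $X_s$, its boundary values have the given components $\psi^-$ and $\varphi^-$, and $\res\psi=m$. The field $\xi$ is a Lipschitz function of these data and vanishes when they do. Moreover,
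\begin{equation}\label{eqn_flux}
\res\varphi=m-\frac1{2\pi i}\int_{[R]}\sigma_s .
\end{equation}
\end{lem}

\begin{proof}
{\em Step 1.} Consider the smooth map of Banach spaces
$$
(s,\xi)\longmapsto\big((\exp\xi)^*\sigma_s,\ \res\psi,\ \psi^-,\ \varphi^-\big),
$$
whose first component is a complex $2$-form on $S$ of class $C^{0,1/2}$. It vanishes at $(0,0)$. The formula $\alpha=\iota_\xi\sigma_0|_S$ identifies normal fields with $(1,0)$-forms on $S$, and the boundary values of $\alpha$ are $\psi\,dy$ and $-\varphi\,dx$. By Cartan's formula, the derivative of our map in $\xi$ at the origin is
$$
\alpha\longmapsto(\bar\partial\alpha,\ \res\psi,\ \psi^-,\ \varphi^-).
$$

We claim that this operator is invertible. A form in its kernel extends holomorphically over the disc at $p$, and with at most a simple pole over the disc at $q$. Such a form on $\PP^1$ is zero. Since arbitrary boundary values extend to $S$, for surjectivity it is enough to reach the elements $(\mu,0,0,0)$. Choose an affine coordinate $z$ on $R\setminus\{q\}$ and write $\mu=g\,d\bar z\wedge dz$. Let $u$ be the Cauchy--Green transform of $g$ over the bounded domain $S$. It is continuous on $\C$, holomorphic outside $S$ and zero at infinity. On $S$ it is of class $C^{1,1/2}$ and satisfies $\partial u/\partial\bar z=g$, see \cite[Chapter I]{Ve}. The form $\alpha=u\,dz$ is holomorphic on the disc at $p$ and has at most a simple pole at $q$, so it is mapped to $(\mu,0,0,0)$.

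The implicit function theorem now gives all assertions except (\ref{eqn_flux}).

{\em Step 2.} Extend $\xi$ over the removed discs. We obtain a cycle homologous to $R$, and the pull-back of $\sigma_s$ vanishes on $S$. By Stokes' formula, the integrals of $dx\wedge dy$ over the discs at $p$ and $q$ are $2\pi i\res\psi$ and $-2\pi i\res\varphi$. This gives (\ref{eqn_flux}).
\end{proof}

\subsection{Uniformization of long tubes}

The next lemma turns geometric bounds on a curve into bounds on its parametrization.

\begin{lem}\label{lem_unif}
Let $\Sigma$ be a simply connected non-compact Riemann surface with a complete conformal metric, and let $o\in\Sigma$. Assume that there is $D\ge1$ such that
\begin{enumerate}
\item every point of $\Sigma$ is the centre $\chi(0)$ of an injective holomorphic map $\chi\colon\Delta\to\Sigma$ with $D^{-1}\le\|\chi'\|\le D$;
\item every point of $\Sigma$ is within distance $D$ of a loop of length at most $D$ which is not contractible in $\Sigma\setminus\{o\}$.
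\end{enumerate}
Then there is a biholomorphism $w\colon\Sigma\to\C$ with $\|dw\|\asymp1+|w|$.
\end{lem}

\begin{proof}
By the uniformization theorem there is an injective holomorphic function $w$ on $\Sigma$ with $w(o)=0$. The set $\chi(\frac12\Delta)$ contains the ball of radius $1/(2D)$ around $\chi(0)$. Koebe's distortion theorem, applied to $w\circ\chi$, therefore shows that $\|dw\|$ changes by a bounded factor along any path of bounded length.

If the distance from $\chi(0)$ to $o$ exceeds $D$, then $w\circ\chi$ omits zero. Koebe's one-quarter theorem gives $\|dw\|\le4D|w|$ at $\chi(0)$. Hence, far from $o$, the function $\kappa=\|dw\|/|w|$ is bounded above, and it too changes by a bounded factor along paths of bounded length. Its integral over a loop as in (2) is at least $2\pi$, because $w$ has non-zero winding number along that loop. So $\kappa$ is also bounded away from zero far from $o$.

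Closed bounded subsets of $\Sigma$ are compact, so $\|dw\|\asymp1+|w|$ everywhere. The metric $|dw|/(1+|w|)$ on $w(\Sigma)$ is then complete, which forces $w(\Sigma)=\C$.
\end{proof}

\subsection{Matching the pieces}

\begin{proof}[Proof of Theorem \ref{thm_glue}]
{\em Step 1.} Put $m_k=-\tau_k(s)/2\pi i$. There are only finitely many triples $(p,R,q)$. So we can choose $L\ge1$ which is a Lipschitz constant, with respect to the sum of the norms of the data, for the components $\varphi^+$ and $\psi^+$ of all the solutions in Lemma \ref{lem_piece}. Put $\delta=3LK\varepsilon$. Let $\mathcal B$ be the set of sequences $(\varphi_k^+,\psi_k^+)_{k\ge0}$ in $\HH^+\times\HH^+$ whose entries have norm at most $\delta$. It is complete in the supremum metric.

Given such a sequence, let $Z_k$ be the neck at $p_k$ provided by Lemma \ref{lem_neck} for $(m_k,\varphi_k^+,\psi_k^+)$, and put
$$
\varphi_k^-=\Phi(m_k,\varphi_k^+,\psi_k^+),\qquad\psi_k^-=\Psi(m_k,\varphi_k^+,\psi_k^+).
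$$
Let $S_k$ be the curve near $R_k$ provided by Lemma \ref{lem_piece} for $(s,m_{k-1},\psi_{k-1}^-,\varphi_k^-)$, or for $(s,\varphi_0^-)$ when $k=0$. Denote by $\widetilde\varphi_k^+$ and $\widetilde\psi_k^+$ the $\HH^+$-components of the boundary values at $p_k$ of $S_k$ and $S_{k+1}$ respectively.

The maps $\Phi$ and $\Psi$ vanish to second order. Hence $\varphi_k^-$ and $\psi_k^-$ are $O(\varepsilon^2)$, and as functions on $\mathcal B$ they have Lipschitz constant $O(\varepsilon)$, uniformly in $k$ and in the walk. For small $\varepsilon$ it follows that
$$
\|\widetilde\varphi_k^+\|,\ \|\widetilde\psi_k^+\|\le L\big(2K\varepsilon+O(\varepsilon^2)\big)\le\delta,
$$
and that $(\varphi_k^+,\psi_k^+)\mapsto(\widetilde\varphi_k^+,\widetilde\psi_k^+)$ is a contraction of $\mathcal B$. From now on we take its fixed point.

{\em Step 2.} The boundary values of adjacent pieces now coincide. Their $\HH^-$-components agree by construction, their $\HH^+$-components by the fixed point property, and their residues by (\ref{eqn_flux}) and the definition of $m_k$. Near a common circle $|x|=1$, the union of $S_k$ and $Z_k$ is the graph of a continuous function on $1/2<|x|<3/2$ which is holomorphic off the circle. By Morera's theorem it is holomorphic. The same holds for $Z_k$ and $S_{k+1}$.

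For small $\varepsilon$ we have $|m_k|\ge\varepsilon/(2\pi K)\ge C_0\delta^2$, so every $Z_k$ is a smooth annulus. Gluing consecutive pieces along their common circles, we get a Riemann surface
$$
\Sigma=S_0\cup Z_0\cup S_1\cup Z_1\cup\cdots
$$
with a holomorphic immersion into $X_s$. The piece $S_0$ is a disc and all other pieces are annuli, so $\Sigma$ is simply connected and non-compact.

{\em Step 3.} Give $\Sigma$ the metric induced by a K\"ahler metric on $X_s$, and choose $o$ in the interior of $S_0$. We check the assumptions of Lemma \ref{lem_unif}. The constants may now depend on $\varepsilon$ and $s$, but not on $k$.

A divergent path crosses infinitely many of the $S_k$, and the lengths of these crossings are bounded below. So the metric is complete.

The fields defining the $S_k$ are bounded in $C^{1,1/2}$. Near the common circles $\Sigma$ is the graph of a bounded holomorphic function on a fixed annulus. Each $Z_k$ is defined by a bounded holomorphic function whose differential has norm at least $\delta$ along $Z_k$. Consequently, in a finite holomorphic atlas of $X_s$, each point of $\Sigma$ has a neighbourhood which is a graph of slope at most one over a disc of fixed radius in its tangent line. This gives assumption (1).

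The $S_k$ have bounded area and diameter. The $Z_k$ have bounded area, by Stokes' formula in the bidisc. By (1), balls of a fixed small radius in $\Sigma$ have area bounded below, so the connected sets $Z_k$ have bounded diameter in $\Sigma$. The common circles have bounded length, and each bounds a disc containing $o$. This gives assumption (2).

Composing the immersion with the inverse of the map $w$ from Lemma \ref{lem_unif}, we obtain a cylindrical curve.
\end{proof}

\section{K3 surfaces: periods and orbits}

Here we collect the known results that we need. A general reference is \cite{Hu}.

\subsection{The period domain}

Let $\Lambda$ be the even unimodular lattice of signature $(3,19)$, and let
$$
\DD=\{[\sigma]\in\PP(\Lambda_\C) : \sigma^2=0,\ \sigma\cdot\bar\sigma>0\}.
$$
We identify $[\sigma]$ with the oriented positive plane $P=\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle\subset\Lambda_\R$. Every point of $\DD$ is the period of a marked K3 surface, whose N\'eron--Severi lattice is $P^\perp\cap\Lambda$. By the Torelli theorem, two K3 surfaces with periods in the same $\mathrm O(\Lambda)$-orbit are isomorphic.

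The period map identifies the base of the universal deformation of a marked K3 surface with a neighbourhood of its period $P_0=[\sigma_0]$. We use the coordinates given by
\begin{equation}\label{eqn_coord}
\sigma_s=\sigma_0+s-\frac{s^2}{2\,\sigma_0\cdot\bar\sigma_0}\,\bar\sigma_0,\qquad s\in P_0^\perp\otimes\C .
\end{equation}
For a primitive vector $v\in\Lambda$ with $v^2>0$, let $\DD_v\subset\DD$ be the set of planes containing $v$. Suppose that $\operatorname{Re}\sigma_0=v$. Then for $s\in iP_0^\perp$ the real part of $\sigma_s$ is a multiple of $v$. Since $\DD_v$ is a submanifold of real dimension $20$, it is given near $P_0$ by the condition $s\in iP_0^\perp$.

\subsection{Orbit closures}

The following consequence of Ratner's theorem \cite{Ra} is due to Verbitsky.

\begin{thm}[{\cite{V1}, \cite[section 2]{V2}}]\label{thm_orbit}
Let $P\in\DD$.
\begin{enumerate}
\item If $P\cap\Lambda=0$, the $\mathrm O(\Lambda)$-orbit of $P$ is dense in $\DD$.
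\item If $P\cap\Lambda=\Z v\ne0$, the orbit of $P$ under the stabilizer of $v$ is dense in $\DD_v$.
\end{enumerate}
\end{thm}

To obtain (2) in this form one applies Ratner's theorem to the lattice $v^\perp$. The group $\mathrm{SO}^\circ(P^\perp)$ is generated by unipotents and is a maximal connected subgroup of $\mathrm{SO}^\circ(v^\perp)$. So the corresponding orbit in the arithmetic quotient is either dense or closed of finite volume. In the second case $P^\perp$ would be rational, by Borel's density theorem.

These orbit closures were used to transfer properties between complex structures in \cite{V1,KLV,Le}, among other works. We handle case (2) by choosing a model surface whose N\'eron--Severi lattice lies in $v^\perp$, as is done in \cite[section 4]{V2} and \cite[section 6.1]{SSV}.

\section{A model surface and its deformations}\label{sec_model}

\subsection{A configuration of six rational curves}

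Let $M$ be the even lattice with basis $E,E',C_0,C_1,C_2,C_3$, in which all basis vectors have square $-2$, we have $E\cdot C_j=E'\cdot C_j=1$, and the remaining products are zero.

\begin{prop}\label{prop_model}
For every primitive $v\in\Lambda$ with $v^2>0$ there is a marked K3 surface $X_0$ with period in $\DD_v$ and N\'eron--Severi lattice $M$, on which the six basis vectors are classes of smooth rational curves forming a normal crossing divisor.
\end{prop}

\begin{proof}
The vector $h=\frac32(E+E')+\sum C_j$ has product $1$ with each basis vector, and $h^2=7$. If $x=aE+a'E'+\sum c_jC_j$ is orthogonal to $h$, then the sum of its coordinates is zero, and
$$
x^2=-2\Big(a^2+a'^2+(a+a')^2+\sum c_j^2\Big).
$$
So $M$ has signature $(1,5)$. A non-zero integral $x\in h^\perp$ has at least two non-zero coordinates, hence $x^2\le-4$.

The group $\mathrm O(\Lambda)$ is transitive on primitive vectors of a given square. So $v$ lies in a unimodular hyperbolic plane, whose orthogonal complement is even unimodular of signature $(2,18)$. The rank of $M$ is less than half the rank of this complement, so $M$ embeds in it primitively, by \cite[Theorem 1.12.4]{Ni}. The space $(M\oplus\Z v)^\perp_\R$ has signature $(1,14)$. Choose in it a very general vector $v'$ with $v'^2=v^2$. A K3 surface $X_0$ with period $[v+iv']$ has N\'eron--Severi lattice $M$.

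No vector of square $-2$ in $M$ is orthogonal to $h$. After changing the marking by a sign and by reflections in such vectors, which fix the period, we may therefore assume that $2h$ is ample. By the Riemann--Roch theorem each basis vector is effective. It has degree one with respect to $h$, and all curves have positive integral degree. So it is represented by a reduced irreducible curve, which is smooth and rational by adjunction. These curves meet transversally because their intersection numbers are at most one. No three of them have a common point, since the dual graph is bipartite.
\end{proof}

\subsection{Walks with bounded partial periods}

For $j=1,2,3$ we call the word $C_0\,E\,C_j\,E'$ the {\em $j$-th loop}. Any infinite concatenation of loops is a walk. Suppose that a complex number $b_R$ is attached to each of the six curves, and let $\ell_j$ be the sum of these numbers along the $j$-th loop. We call $(b_R)$ {\em balanced} if
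\begin{enumerate}
\item $|b_R-1|<1/10$ for $R=C_0,E,C_1,E'$, and $|b_R|<5$ for $R=C_2,C_3$;
\item the convex hull of $\ell_1,\ell_2,\ell_3$ contains $0$.
\end{enumerate}

\begin{lem}\label{lem_walk}
If $(b_R)$ is balanced, there is a walk such that $1/2\le|b_{R_0}+\dots+b_{R_k}|\le124$ for all $k$.
\end{lem}

\begin{proof}
We start with twenty copies of the first loop. Along this part the partial sums have real part at least $9/10$ and modulus at most $88$. The last of them has real part at least $72$.

Choose $\lambda_j\ge0$, not all zero, with $\sum\lambda_j\ell_j=0$. List the pairs $(n,j)$ with $n\ge1$ and $\lambda_j>0$ in non-decreasing order of $n/\lambda_j$, and append the $j$-th loop for each pair in turn. At any stage, let $\theta$ be the last value of $n/\lambda_j$ that was used, and let $n_j$ be the number of appended loops of type $j$. Then $|n_j-\theta\lambda_j|\le1$, so
$$
\Big|\sum n_j\ell_j\Big|\le\sum|\ell_j|\le27 .
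$$
An incomplete loop contributes at most $9$. Hence all later partial sums are within $36$ of the sum over the first twenty loops.
\end{proof}

\begin{thm}\label{thm_open}
Let $v\in\Lambda$ be primitive with $v^2>0$. The set of periods of K3 surfaces which contain a cylindrical curve includes a non-empty open subset of $\DD$ and a non-empty open subset of $\DD_v$.
\end{thm}

\begin{proof}
Take the universal deformation of the surface $X_0$ from Proposition \ref{prop_model}, with the coordinates (\ref{eqn_coord}) and $\sigma_0=v+iv'$. For each of the six curves we have $\int_{[R]}\sigma_s=s\cdot R$. Put $b_R(s)=-i\,s\cdot R$. The linear map $s\mapsto(b_R(s))$ sends $P_0^\perp\otimes\C$ onto $\C^6$, and it sends $iP_0^\perp$ onto $\R^6$.

Order the curves as $C_0,E,C_1,E',C_2,C_3$. For
$$
b=(1,1,1,1,-4+i,-4-i)
$$
the numbers $\ell_j$ are $4$ and $-1\pm i$, and $0$ is an interior point of their convex hull. So all nearby vectors in $\C^6$ are balanced. For $b=(1,1,1,1,-4,-4)$ we have $\ell_1>0>\ell_2$, so all nearby vectors in $\R^6$ are balanced.

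We thus find non-empty bounded open sets $\Omega\subset P_0^\perp\otimes\C$ and $\Omega_v\subset iP_0^\perp$ on which $(b_R(s))$ is balanced. By Lemma \ref{lem_walk}, every $s\in\varepsilon\Omega\cup\varepsilon\Omega_v$ satisfies the inequalities of Theorem \ref{thm_glue} for a suitable walk, with $K$ independent of $s$ and $\varepsilon$. For small $\varepsilon$, the sets $\varepsilon\Omega$ and $\varepsilon\Omega_v$ are the required open subsets.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm_main}}\label{sec_proof_main}

Choose a marking of the K3 surface $X$, and let $P$ be its period.

{\em Case 1: $P\cap\Lambda=0$.} By Theorem \ref{thm_orbit}, the orbit of $P$ meets the open subset of $\DD$ given by Theorem \ref{thm_open}, applied with any $v$. By the Torelli theorem, $X$ is isomorphic to a surface containing a cylindrical curve.

{\em Case 2: $P\cap\Lambda=\Z v\ne0$.} The orbit of $P$ meets the open subset of $\DD_v$ given by Theorem \ref{thm_open}, and we conclude in the same way.

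{\em Case 3: $P\cap\Lambda$ has rank two.} Then $X$ has Picard number $20$, so it has an elliptic fibration with a section \cite{SI}. We apply Proposition \ref{prop_elliptic}.

The remaining assertions follow from Proposition \ref{prop_cyl}. \qed

\subsection{Proof of Theorem \ref{thm_sharp}}\label{sec_proof_sharp}

{\em Step 1.} In the coordinates (\ref{eqn_coord}), the function $Q_\beta(s)=\sigma_s\cdot\beta$ is a polynomial of degree at most two. The linear map $\beta\mapsto Q_\beta$ is injective, so $\|Q_\beta\|\asymp\|\beta\|$. By the standard sublevel estimate for polynomials of bounded degree, there is $\kappa>0$ such that the set $\{|Q_\beta|\le t\|\beta\|\}$ has measure $O(t^\kappa)$ in a fixed ball, uniformly in $\beta\ne0$. We take $t=\|\beta\|^{-23/\kappa}$ and sum over the lattice $\Lambda$ of rank $22$. The Borel--Cantelli lemma gives the first assertion.

{\em Step 2.} Let $X$ be Diophantine and let $f$ be non-constant. In what follows $c$ and $C$ denote positive constants which do not depend on $f$. The function $A_f$ is unbounded. Otherwise $f$ would extend to a rational curve, and its non-zero class would have period zero.

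We use the exponential decay of area on long annuli \cite[Lemma 4.7.3]{MS}. It gives $\eta>0$ with the following property: if a holomorphic map from $\{r\le|z|\le e^Lr\}$ to $X$, with $L\ge4$, has area at most $\eta$, then the middle annulus of logarithmic width one has area at most $Ce^{-L/2}$. By the Cauchy--Schwarz inequality, the image of some circle in this middle annulus has squared length at most $Ce^{-L/2}$. For large $L$ this loop bounds a smooth disc in $X$ of area at most $Ce^{-L/2}$.

For $k\ge1$ define $r_k$ by $A_f(r_k)=k\eta$, and put $L_k=\log(r_{k+1}/r_k)$. Let $I(\lambda)=\{k\ge1:L_k\ge\lambda\}$, where $\lambda\ge\lambda_0$ and $\lambda_0$ is a large constant. For $k\in I(\lambda)$ choose a circle as above, of radius $\rho_k\in[r_k,r_{k+1}]$. Close up $f(\{|z|\le\rho_k\})$ by a disc of area at most $Ce^{-\lambda/2}\le\eta/4$, and let $\beta_k\in H_2(X,\Z)$ be the resulting class. Put also $\beta_0=0$.

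{\em Step 3.} Let $k,l\in I(\lambda)\cup\{0\}$ with $l\ge k+2$. The class $\beta_l-\beta_k$ is represented by at most two small discs and a piece of the curve $f$ whose area is between $\eta$ and $(l-k+1)\eta$. Since $f^*\sigma=0$, we get
$$
\int_{\beta_l-\beta_k}\omega\ge\frac\eta2,\qquad
\|\beta_l-\beta_k\|\le C(l-k),\qquad
\Big|\int_{\beta_l-\beta_k}\sigma\Big|\le Ce^{-\lambda/2}.
$$
The first inequality shows that this class is non-zero. The other two, together with the Diophantine condition, give
$$
l-k\ge g(\lambda):=c\,e^{\lambda/(2\nu)}.
$$
Taking $k=0$, we see that $I(\lambda)\cap[2,n]$ is empty if $n<g(\lambda)$. For $n\ge g(\lambda)$ it has at most $2(n/g(\lambda)+1)\le4n/g(\lambda)$ elements. Therefore
$$
\log\frac{r_{n+1}}{r_2}=\sum_{k=2}^nL_k\le n\lambda_0+\int_{\lambda_0}^\infty\frac{4n}{g(\lambda)}\,d\lambda\le Cn .
$$
It follows that $A_f(r)\ge c\log(r/r_2)$ for $r\ge r_2$. Integrating this inequality completes the proof. \qed

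\subsection{Proof of Corollary \ref{cor_class}}\label{sec_proof_cor}

Clearly (1) implies (2). Suppose that (3) fails. By the classification of surfaces, $Y$ is bimeromorphic to an irrational ruled surface, a torus or a bielliptic surface. So a connected finite \'etale cover of $Y$ has a non-constant Albanese map. A Zariski dense entire curve in $Y$ lifts to a Zariski dense curve $f$ in this cover. Hence $f^*\alpha=g\,dz\ne0$ for some holomorphic $1$-form $\alpha$. For large $r$ we obtain $A_f(r)\ge c\int_{|z|<r}|g|^2\ge c'r^2$, and the order is at least two. Thus (2) implies (3).

Assume (3). If $Y$ is rational, (1) follows from Theorem \ref{thm_CW}. On a K3 surface it follows from Theorem \ref{thm_main}, and on an Enriques surface we project a cylindrical curve from the K3 cover. It remains to pass to the blow-up of a point. A Zariski dense curve $f$ lifts to a Zariski dense curve $\widetilde f$ in the blow-up. The blow-up has a K\"ahler form equal to the pull-back of $\omega$ minus a small multiple of a curvature form of the exceptional divisor. By the first main theorem of Nevanlinna theory, the characteristic function of $\widetilde f$ with respect to this curvature form is bounded below. So $T_{\widetilde f}\le T_f+O(1)$, and $\widetilde f$ has order zero. \qed

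\end{document}
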